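\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\Q}{\mathcal Q}
\newcommand{\pa}{\partial}
\newcommand{\at}{{\tilde t}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Failure of decay for defocusing cubic wave systems on Kerr spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that large solutions of defocusing wave systems outside a rotating black hole need not decay. Given a compact range of spins inside $0<|a|/M<1$, we construct one positive definite quartic form $F$ such that, on every Kerr exterior in that range, the system $\Box_g\phi=\nabla F(\phi)$ has a smooth finite energy solution which decays nowhere and whose energy grows linearly in time. For slow rotation we prove that no solution of any such system gains energy at a faster rate.
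\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the result}

Let $g$ be the Kerr metric with mass $M$ and angular momentum $aM$, where $|a|<M$. We study large solutions of
\begin{equation}\label{nlw}
\Box_g\phi=\nabla F(\phi).
\end{equation}
Here $\phi$ takes values in $\R^n$, and $F$ is a \emph{positive definite quartic form}: a homogeneous polynomial of degree four with constant coefficients, positive away from the origin. The case $n=1$ is the defocusing cubic equation $\Box_g\phi=\phi^3$. Every system \eqref{nlw} is massless and energy subcritical, and obeys the dominant energy condition.

For small data, Tohaneanu \cite{To} proved that cubic waves on slowly rotating Kerr decay like $t^{-1}\langle t-r^*\rangle^{-1}$. In Minkowski space and in Schwarzschild, the defocusing sign makes smallness unnecessary for decay. It is natural to ask whether this remains so when the black hole rotates.

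For systems the answer is no, however slow the rotation. For a suitable $F$ we construct a smooth solution of finite initial energy such that
\begin{equation}\label{intro1}
|\phi|\approx|\pa_t\phi|\approx \frac1r\quad\text{inside a forward light cone},\qquad E[\phi](t)\approx 1+t.
\end{equation}
Inside the cone its energy--momentum tensor is independent of time. It draws energy from the black hole at a constant rate and radiates it to infinity. A single $F$ works for all masses and for any prescribed compact range of $|a|/M$ in $(0,1)$. In the other direction, if $|a|/M$ is below an absolute constant, then all solutions of all systems \eqref{nlw} satisfy
\begin{equation}\label{intro2}
E[\phi](t)\lesssim E[\phi](0)+t.
\end{equation}
The growth in \eqref{intro1} is then optimal. The precise statements are Theorems~\ref{main} and~\ref{upper}.

The number $n$ is large, and the question of decay for $n=1$ remains open. Our result shows that a proof of large data energy boundedness for $n=1$ has to use more than positivity and homogeneity of the potential. The data we construct are not claimed to have compact support, but the solution is purely outgoing inside the cone, so the failure of decay is not caused by incoming radiation. We do not address its stability.

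\subsection{History}

Linear waves on Kerr have bounded energy and satisfy local energy decay; see \cite{TT} for small $a$ and \cite{DRS} for $|a|<M$. Small data global existence for power nonlinearities was proved in \cite{BSt} and \cite{LMSTW}, and the full subextremal range is treated in \cite{DHRT2} and \cite{Hi}. The decay rates of \cite{To} were refined to asymptotic expansions in \cite{LX}.

For large data on Schwarzschild, Blue and Soffer \cite{BSo} proved a spacetime integral estimate, and Mei, Wei and Yang \cite{MWY} proved pointwise decay for a range of defocusing powers including the cubic one. The Morawetz estimates in these works come from multipliers that apply equally to every system \eqref{nlw}. On Kerr, Nicolas \cite{Ni} proved large data global existence for the defocusing cubic equation. We are not aware of an earlier theorem on the long time behavior of its general large solutions, or of those of \eqref{nlw}.

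Superradiance is known to cause growth once a confining mechanism is supplied. This may be a mirror \cite{PT}, a Klein--Gordon mass \cite{SR1}, or an external potential \cite{Mo}. Massive fields also admit non-radiating bound states \cite{HRR}, \cite{CS}. None of these ingredients is present in \eqref{nlw}, whose linearization at zero is stable.

In our construction the field confines itself. At $r=3M$, light circling with the black hole is pushed outward and light circling against it is pushed inward. A thin ring containing both can therefore hold itself together against its own pressure. The ring absorbs energy from the horizon in one superradiant mode and emits it to infinity in others, keeping its own energy and angular momentum fixed. A similar balance underlies the floating orbits of Press and Teukolsky \cite{PT}.

To turn this picture into a solution we use the method introduced by Tao \cite{Tao} for supercritical blowup. One chooses first the quadratic expressions $|\phi|^2$ and $\pa_\alpha\phi\cdot\pa_\beta\phi$, then $\phi$ by an isometric embedding, and last the potential. This gives a potential that is merely smooth away from the origin and is tied to one value of $a$. A nondegeneracy argument and a singular perturbation by auxiliary fields then give a polynomial that works for an interval of $a$.

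Section 2 fixes notation and states the theorems. Section 3 proves \eqref{intro2} and is independent of what follows. Section 4 contains the linear estimates. In Section 5 we build the ring and the quadratic expressions, and in Section 6 the field and a smooth potential. Section 7 makes this solution nondegenerate. Section 8 replaces the potential by a polynomial, and Section 9 produces finite energy data.

\section{The Kerr metric and function spaces}

\subsection{The Kerr metric}

In Boyer--Lindquist coordinates $(t,r,\theta,\varphi_0)$ put
\[
z=\cos\theta,\qquad \Delta=r^2-2Mr+a^2,\qquad \rho^2=r^2+a^2z^2 .
\]
The inverse metric is $\rho^{-2}G$, where
\begin{equation}\label{BL}
G=\Delta\pa_r^2+\pa_\theta^2-\frac{((r^2+a^2)\pa_t+a\pa_{\varphi_0})^2}{\Delta}
+\frac{(\pa_{\varphi_0}+a\sin^2\theta\,\pa_t)^2}{\sin^2\theta}.
\end{equation}
The event horizon lies at $r_+=M+\sqrt{M^2-a^2}$ and has angular velocity $\omega_H=a/(2Mr_+)$. Set
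\[
dr^*=\frac{r^2+a^2}{\Delta}dr,\qquad v=t+r^*,\qquad d\varphi=d\varphi_0+\frac a\Delta dr .
\]
The ingoing coordinates $(v,r,\theta,\varphi)$ define the smooth structure at the future horizon. Let $\at=v-\mu(r)$, with $\mu$ smooth on $[r_+,\infty)$, be a function with spacelike level sets that equals $t$ for large $r$. On $\M=\{\at\ge0,\ r\ge r_+\}$ we use the nondegenerate energy
\[
E[\phi](\at)=\int_{r_+}^\infty\!\!\int_{\Sp^2}\bigl(|\pa\phi|^2+|\phi|^4\bigr)r^2\,dA\,dr,
\qquad |\pa\phi|^2=|\pa_\at\phi|^2+|\pa_r\phi|^2+r^{-2}|\nabla_{\Sp^2}\phi|^2,
\]
computed in the coordinates $(\at,r,\theta,\varphi)$. We write $\tilde r=r+2M\log(r/M)$. As usual, $A\approx B$ means $A\lesssim B\lesssim A$.

\begin{theorem}\label{main}
Let $I\subset(0,1)$ be compact. There are an integer $n$ and a positive definite quartic form $F$ on $\R^n$ with the following property. Whenever $|a|/M\in I$, the system \eqref{nlw} has a solution $\phi\in C^\infty(\M;\R^n)$ such that
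\[
E[\phi](\at)\approx1+\at\qquad\text{for all }\at\ge0,
\]
and, for some constant $C$,
\[
|\phi|\approx|\pa_\at\phi|\approx r^{-1}\qquad\text{when }\at-\tilde r\ge C.
\]
In this region $|\phi|$ and the energy--momentum tensor of $\phi$ are stationary and axisymmetric, and $r\phi$ is Lipschitz up to future null infinity in the coordinates \eqref{hyp} below.
\end{theorem}

When $a=0$, conservation of the energy associated with $\pa_t$ rules out such a solution.

\begin{theorem}\label{upper}
There is an absolute constant $a_0>0$ such that the following holds for $|a|\le a_0M$. For every $n\ge1$, every positive definite quartic form $F$ on $\R^n$, and every smooth solution of \eqref{nlw} on $\M$,
\[
E[\phi](\at)\le C\bigl(E[\phi](0)+\at\bigr),\qquad \at\ge1,
\]
with $C$ independent of $\phi$.
\end{theorem}

The system is invariant under $(g,\phi)\mapsto(M^2g,\phi/M)$, and the sign of $a$ is changed by a reflection. From now on $M=1$, and outside Section 3 we assume $0<a<1$.

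\subsection{Hyperboloidal coordinates and modes}

We use the coordinates $(\tau,x,\theta,\varphi)$, where (compare \cite{Ma})
\begin{equation}\label{hyp}
\tau=v-2r-4\log r,\qquad x=1/r .
\end{equation}
Let $x_+=1/r_+<1$, let $\X=[0,x_+]\times\Sp^2$, and denote its interior by $\X^\circ$. With $\Gamma=x^4\Delta=x^2(1-2x+a^2x^2)$ one finds
\begin{equation}\label{G}
\begin{split}
G={}&\Gamma\pa_x^2+2\Bigl(\bigl(1-(8-a^2)x^2+4a^2x^3\bigr)\pa_\tau-ax^2\pa_\varphi\Bigr)\pa_x+g_{\Sp^2}^{-1}\\
&-\bigl(8(1+2x)(2-a^2x)-a^2\sin^2\theta\bigr)\pa_\tau^2-2a(1+4x)\pa_\tau\pa_\varphi .
\end{split}
\end{equation}
The level sets of $\tau$ are spacelike, and $x=0$ is future null infinity. Put $\varrho=1+a^2x^2z^2$. The metric $\hat g=x^2g$ is smooth on $\R\times\X$, with inverse $G/\varrho$ and volume form $\varrho\,d\tau\,dx\,dA$. Moreover
\[
\Box_g(x\psi)=x^3L\psi,\qquad L=\Box_{\hat g}-U,\qquad U=2x(1-a^2x)/\varrho\ge0 .
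\]
Thus $\phi=x\psi$ solves \eqref{nlw} exactly when
\begin{equation}\label{conf}
L\psi=\nabla F(\psi).
\end{equation}
We write $P=\varrho L$.

A function or tensor on $\R\times\X$ is \emph{invariant} if it is preserved by $\pa_\tau$ and $\pa_\varphi$. A \emph{mode} of frequency $(\omega,m)\in\R\times\mathbb Z$ is a complex function with $\pa_\tau\psi=-i\omega\psi$ and $\pa_\varphi\psi=im\psi$. We identify it with its restriction to $\tau=0$. The frequency is \emph{admissible} if $\omega\ne0$ and $\omega\ne m\omega_H$. On modes,
\begin{equation}\label{Pmode}
P=\pa_x\Gamma\pa_x+2ib(x)\pa_x+c(x)-\mathcal L,\qquad \mathcal L=-\Delta_{\Sp^2}+a^2\omega^2\sin^2\theta .
\end{equation}
Here $b$ and $c$ are polynomials, $b$ is real, $\Im c=b'$, and
\begin{equation}\label{bends}
b(0)=-\omega,\qquad b(x_+)=2x_+(\omega-m\omega_H).
\end{equation}
The principal part of \eqref{Pmode} is elliptic in $\X^\circ$ and does not depend on the frequency. Hence a vector of modes that solves $Pw=Vw$, with $V$ a smooth matrix, is smooth in $\X^\circ$. By Aronszajn's unique continuation theorem \cite{Ar}, a solution on a connected open set vanishes identically if it vanishes near one point.

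Our function spaces are
\[
Y^s=C([0,x_+];H^s(\Sp^2)),\qquad Y^\infty=\bigcap_sY^s,\qquad
\|h\|_{s,*}=\|\Gamma^{-1/8}h\|_{L^2_xH^s}\lesssim\|h\|_{Y^s}.
\]
For $s\ge2$ the space $Y^s$ is an algebra. To compare different values of $a$ we rescale the interval $[0,x_+]$. We identify $\C^n$ with $\R^{2n}$, and a dot always denotes the real inner product.

\section{An upper bound for the energy}

We prove Theorem~\ref{upper} with a multiplier that vanishes near the trapped set, as in \cite{DHRT1}. Its lower order error, which has no sign, is controlled by the quartic potential.

Let $T_{\alpha\beta}=\pa_\alpha\phi\cdot\pa_\beta\phi-g_{\alpha\beta}(\frac12\pa^\gamma\phi\cdot\pa_\gamma\phi+F(\phi))$. For a vector field $X$ and a function $q$, set
\[
J_\alpha=T_{\alpha\beta}X^\beta+q\,\phi\cdot\pa_\alpha\phi-\tfrac12(\pa_\alpha q)|\phi|^2,\qquad
B=-\tfrac12\mathcal L_Xg^{-1}+(q-\tfrac12\dv X)g^{-1}.
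\]
Since $\phi\cdot\nabla F=4F$ and $\tr B=4q-\dv X$, we have
\begin{equation}\label{divJ}
\dv J=B^{\alpha\beta}\pa_\alpha\phi\cdot\pa_\beta\phi+(\tr B)F(\phi)-\tfrac12(\Box_gq)|\phi|^2 .
\end{equation}

Let $I_0=[2.9,3.1]$. Choose $f(r)$ equal to $0$ on $I_0$ and smooth with $f_r>0$ elsewhere, such that $|f|=\operatorname{dist}(r,I_0)^6$ near $I_0$ and $f=1-1/r$ for large $r$. Let $\pa_{r^*}$ be the Boyer--Lindquist vector field, which extends smoothly across the horizon. For small $\delta>0$ take
\[
X_0=f\pa_{r^*},\qquad q=\tfrac12\dv X_0-\frac f{r^2}-\delta\frac{|f|}{r^2}\Bigl(1-\frac2r\Bigr).
\]
When $a=0$, the pair $(X_0,q)$ gives
\[
B=f_r\pa_{r^*}^2+f\frac{r-3}{r^4}g_{\Sp^2}^{-1}
+\delta\frac{|f|}{r^2}\Bigl(\pa_t^2-\pa_{r^*}^2-\frac{r-2}{r^3}g_{\Sp^2}^{-1}\Bigr).
\]
For $\delta$ small this is nonnegative, and $\tr B\gtrsim(1-2/r)f_r+|f|/r$. Outside $I_0$, the form $B$ degenerates only at $r=2$, where its kernel is spanned by $dr$.

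We now use the red shift \cite{DR}. In ingoing coordinates let $X_1=-\chi(r)\pa_r$, where $\chi\ge0$ equals $1$ near $r=2$ and vanishes for $r\ge2.5$. Its contribution to $B(dr,dr)$ at $r=2$ is positive. Take $X=X_0+\delta'X_1+C\pa_t$, with $\delta'>0$ small and then $C$ large. Then $X$ is uniformly future timelike, $B$ and $\tr B$ are strictly positive for $2\le r\le2.5$, and for $r\ge2.5$
\begin{equation}\label{Bpos}
B\gtrsim f_r\pa_{r^*}^2+\frac{|f|}{r^2}\bigl(\pa_t^2+\pa_{r^*}^2+r^{-2}g_{\Sp^2}^{-1}\bigr),\qquad \tr B\gtrsim f_r+\frac{|f|}r .
\end{equation}
For $a\neq0$ use the same definitions. In $r\ge2.5$ the tensor $B$ changes by $O(|a|)f_r\pa_{r^*}^2$ plus a tensor of size $O(|a||f|r^{-3})$ in an orthonormal frame. So all these properties persist on $r\ge r_+$ for $|a|\le a_0$.

By \eqref{divJ} and $F\gtrsim|\phi|^4$, we have $\dv J=0$ for $r\in I_0$, and elsewhere
\[
\dv J\ge-C(\Box_gq)^2/\tr B.
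\]
The quotient is $O(\operatorname{dist}(r,I_0))$ near $I_0$. It is $O(r^{-7})$ at infinity, because $q$ equals $1/r$ plus a symbol of order $-2$. It is therefore integrable in space.

The terms of $J$ that contain $q$ are bounded by $\eta(|\pa\phi|^2+|\phi|^4)+C_\eta r^{-4}$ for any $\eta>0$. Hence the flux through a slice is comparable to $E[\phi]$ up to an additive constant. On the horizon, with generator $K=\pa_t+\omega_H\pa_\varphi$, the flux density is
\[
T(X,K)+q\,\phi\cdot K\phi\ge c(|K\phi|^2+|\phi|^4)-C .
\]
Apply the divergence theorem in the part of a time slab lying below a spacelike cone, and let the cone recede to infinity. This proves Theorem~\ref{upper}.

\section{Estimates for the resolvent}

\begin{lemma}\label{res}
Fix an admissible frequency and $s\ge0$. For each mode $h\in Y^s$ there is a unique mode $\psi=Rh\in Y^s$ with $P\psi=h$ and $\Gamma\pa_x\psi\to0$, as a distribution on $\Sp^2$, at both ends of $[0,x_+]$. It satisfies
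\begin{equation}\label{Rbound}
\|Rh\|_{Y^{s+1/4}}\lesssim\|h\|_{s,*}.
\end{equation}
The operator $R$ is compact on $Y^s$ and norm continuous in $(\omega,a)$.
\end{lemma}

In particular $RP\psi=\psi$ for every mode that is smooth on $\X$.

\begin{proof}
Expand in eigenfunctions of $\mathcal L$ with azimuthal number $m$, and consider one eigenvalue $\lambda$. Define the real phase $\gamma(r)$ by $e^{-i\omega\tau+im\varphi}=e^{i\gamma}e^{-i\omega t+im\varphi_0}$. Put $u=(1+a^2x^2)^{1/2}e^{i\gamma}\psi$, and transform $h$ in the same way. With primes denoting $\pa_{r^*}$, we get the usual radial equation (see \cite{SR2})
\begin{equation}\label{ode}
u''+qu=wh,\qquad q=q_0-\lambda w,\qquad w=\frac{\Delta}{(r^2+a^2)^2}.
\end{equation}
Here $q_0$ is a real rational function of $r$, independent of $\lambda$, with $q_0=\omega^2+O(r^{-3})$ and $q_0(r_+)=(\omega-m\omega_H)^2$. The boundary conditions become $u'-i\omega u\to0$ at $r^*=\infty$ and $u'+i(\omega-m\omega_H)u\to0$ at $r^*=-\infty$.

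Mode stability on the real axis \cite{SR2} states that for real $\omega\ne0$ no nonzero homogeneous solution satisfies both conditions. So variation of constants solves \eqref{ode} uniquely. In terms of $\psi$ and $x$, the kernel of the solution operator is bounded, and continuous on $[0,x_+]\times(0,x_+)$ jointly with the parameters. For each eigenvalue this operator is therefore compact on $C([0,x_+])$ and norm continuous. The whole lemma follows by summation once we show, for large $\lambda$ and locally uniformly in $(\omega,a)$, that
\begin{equation}\label{odebound}
A:=\sup|u|\lesssim\lambda^{-1/8}\qquad\text{if }\int w^{3/4}|h|^2dr^*\le1 .
\end{equation}
Note here that $w^{3/4}dr^*\approx\Gamma^{-1/4}|dx|$.

Fix $r_1$ large. On each half line $\pm r^*\ge r_1$ write $q=\kappa^2-V$, with $\kappa=\omega$ on the right and $\kappa=\omega-m\omega_H$ on the left. For large $\lambda$ we have $V\approx\lambda w$ and $|V'|\gtrsim\lambda w^{3/2}$, and $V$ decreases toward the end of the half line.

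First consider the interval $\mathcal I=\{\lambda w\ge C_0\}$, where $C_0$ is so large that $-q\ge\lambda w/2\ge1$ there. Let $u_1$ solve \eqref{ode} on $\mathcal I$ with zero boundary values. Multiplying by $\bar u_1$ gives $\|u_1\|_{H^1}\lesssim\lambda^{-1/2}$. The maximum principle, applied to $u-u_1$, then yields
\begin{equation}\label{barrier}
\sup_{\mathcal I}|u|\le\max_{\pa\mathcal I}|u|+C\lambda^{-1/2},\qquad |u(\pm r_1)|\lesssim\lambda^{-1/2}+e^{-c\sqrt\lambda}A .
\end{equation}

Next consider the right half line; the left one is the same after a reflection. With $Du=u'-i\kappa u$ we have
\[
\Bigl(\frac{|Du|^2-V|u|^2}{1+V}\Bigr)'=\frac{|V'|(|Du|^2+|u|^2)}{(1+V)^2}+\frac{2\Re(wh\overline{Du})}{1+V}.
\]
Let $B$ be the integral over the half line of the first term on the right. Then
\begin{equation}\label{Bineq}
B\le|u(r_1)|^2+2\int_{r_1}^\infty\frac{w|h||Du|}{1+V}.
\end{equation}
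On $\mathcal O=\{V\le\kappa^2/2\}$ we have
\[
\int_{\mathcal O}w|h|\le\Bigl(\int_{\mathcal O}w^{5/4}\Bigr)^{1/2}\lesssim\lambda^{-3/8}.
\]
There the function $e=|u'|^2+q|u|^2$ satisfies $\inf e\lesssim B$ and $|e'|\lesssim|V'|e+w|h|e^{1/2}$. Gronwall's inequality gives
\[
\sup_{\mathcal O}(|u|+|u'|)\lesssim B^{1/2}+\lambda^{-3/8}.
\]
Off $\mathcal O$ we use Cauchy--Schwarz and $w^2/|V'|\lesssim\lambda^{-3/4}w^{3/4}$. Thus the integral in \eqref{Bineq} is $O(\lambda^{-3/8}B^{1/2}+\lambda^{-3/4})$, and \eqref{barrier} gives
\[
B\lesssim\lambda^{-3/4}+\lambda^{-1}A^2.
\]

Within unit distance of a point between $\mathcal I$ and $\mathcal O$ we have $V\approx1$ and $|V'|\gtrsim\lambda^{-1/2}$. By Sobolev embedding, $|u|^2\lesssim\lambda^{1/2}B$ at such a point. Altogether $A^2\lesssim\lambda^{-1/4}+\lambda^{-1/2}A^2$, which proves \eqref{odebound}.
\end{proof}

At zero frequency, $P=\pa_x\Gamma\pa_x+\Delta_{\Sp^2}-\varrho U$ obeys a maximum principle.

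\begin{lemma}\label{zero}
Let $\mathbf b\in Y^2$ be an invariant real symmetric matrix with $\mathbf b\ge c>0$. For $\eps>0$, the operator $\mathbf b-\eps^2P$ has an inverse on invariant vectors in $Y^2$. The norm of the inverse is bounded in terms of $c$ and $\|\mathbf b\|_{Y^2}$, uniformly in $\eps$ and $a$. Moreover $(1-\eps^2P)^{-1}$ maps $Y^s$ to $Y^{s+1}$.
\end{lemma}

\begin{proof}
On spherical harmonics of degree $\ell$, the operator $1-\eps^2P$ has regular singular points at both ends. The exponents are $0,0$ at $x_+$, and have opposite signs at $0$. For a continuous right hand side there is thus a unique bounded solution, and it is continuous up to the ends. By the maximum principle the kernels $G_\ell$ satisfy
\[
0\le G_{\ell+1}\le G_\ell,\qquad \int G_\ell(x,x')\,dx'\le(1+\eps^2\ell(\ell+1))^{-1}.
\]
Minkowski's inequality on dyadic ranges of $\ell$ gives the last assertion. It also shows that $(1-\eps^2P)^{-1}$ has norm at most $1$ for each of the equivalent norms
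\[
\sup_x\bigl(\|h\|_{L^2(\Sp^2)}+\delta\|\Delta_{\Sp^2}h\|_{L^2(\Sp^2)}\bigr),\qquad\delta>0,
\]
on $Y^2$.

Let $K=\sup|\mathbf b|$. Multiplication by $1-\mathbf b/K$ has norm at most $1-c/(2K)$ once $\delta$ is small. This follows from Leibniz's rule and the inequality $\|h\|_{W^{1,4}}\le\eta\|\Delta_{\Sp^2}h\|_{L^2}+C_\eta\|h\|_{L^2}$ on $\Sp^2$. Now write
\[
\mathbf b-\eps^2P=K\bigl[(1-K^{-1}\eps^2P)-(1-\mathbf b/K)\bigr]
\]
and use a Neumann series.
\end{proof}

We also need regularity at the ends. Suppose that $\psi$ and $P\psi$ lie in $Y^\infty$, and that $\Gamma\pa_x\psi\to0$ at both ends. At zero frequency the last condition is automatic: the limits exist, and they vanish because $\psi$ is bounded. Put $f=P\psi-c\psi+\mathcal L\psi$, and let $\vartheta'=2b/\Gamma$. Then \eqref{Pmode} gives
\begin{equation}\label{transport}
\Gamma\pa_x\psi(x)=\int_{x_0}^xe^{i(\vartheta(x')-\vartheta(x))}f(x')\,dx',\qquad x_0\in\{0,x_+\}.
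\end{equation}

Near $x_+$, the function $\Gamma$ has a simple zero, and $\vartheta$ is a real multiple of $\log(x_+-x)$ plus a smooth function. Substituting $x'=x_++y(x-x_+)$, $0\le y\le1$, shows that
\begin{equation}\label{horreg}
f\in C^j_xH^s\ \Longrightarrow\ \psi\in C^{j+1}_xH^s\qquad\text{up to }x=x_+ .
\end{equation}
Near $0$ we have, with norms taken in any $H^s(\Sp^2)$,
\begin{equation}\label{scri1}
\|\pa_x\psi(x)\|\lesssim x^{-2}\int_0^x\|f\|.
\end{equation}
If $\omega\ne0$, then $|\vartheta'|\approx x^{-2}$, and also
\begin{equation}\label{scri2}
\|\pa_x\psi(x)\|\lesssim\sup_{(0,x]}\bigl(\|f\|+\|x\pa_xf\|\bigr),\qquad \|\psi(x)-\psi(0)\|\lesssim\int_0^x\|f\| .
\end{equation}
The first bound follows by integrating by parts in \eqref{transport}. The second follows from Fubini's theorem, since $e^{-i\vartheta}/\Gamma$ has a bounded primitive near $0$.

\begin{lemma}\label{smooth}
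If $h$ is a smooth mode with compact support in $\X^\circ$, then $Rh$ is smooth on $\X$.
\end{lemma}

\begin{proof}
We have $\psi=Rh\in Y^\infty$, and \eqref{horreg} gives smoothness at $x_+$ by induction. Since $b(0)\ne0$, there is a formal power series solution at $x=0$ with leading term $\psi(0)$. Let $\tilde\psi$ be a Borel sum of it. By \eqref{scri2},
\[
\|(\psi-\tilde\psi)(x)\|_{H^s}\lesssim\int_0^x\|\psi-\tilde\psi\|_{H^{s+2}}+O(x^\infty).
\]
Iteration gives $\psi-\tilde\psi=O(x^\infty)$. The same holds for all derivatives, by \eqref{scri1} and the equation.
\end{proof}

\section{A stationary stress tensor}

From here on, traces and divergences refer to $\hat g$. The \emph{Gram data} of a vector valued function $\psi$ are
\[
N=|\psi|^2,\qquad H_{\alpha\beta}=\pa_\alpha\psi\cdot\pa_\beta\psi.
\]
They add under direct sums, and the Gram data of a mode are invariant. For any function $N$ and symmetric tensor $H$ define the linear expressions
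\[
\mathcal V(N,H)=\tfrac14\bigl(\tfrac12\Box_{\hat g}N-UN-\tr H\bigr),\qquad
\mathcal C(N,H)=\dv H-\tfrac12d\tr H-\tfrac12U\,dN-d\mathcal V .
\]
For the Gram data of $\psi$, the product rule gives
\begin{equation}\label{VC}
\mathcal V=\tfrac14\psi\cdot L\psi,\qquad \mathcal C=L\psi\cdot d\psi-\tfrac14d(\psi\cdot L\psi).
\end{equation}
A nowhere vanishing solution of \eqref{conf} thus has $\mathcal V=F(\psi)>0$ and $\mathcal C=0$. We call $(N,H)$ \emph{positive} if the quadratic form
\[
(s,\xi)\mapsto s^2N+s\,dN(\xi)+H(\xi,\xi)
\]
is positive definite at every point of $\R\times\X$. For Gram data this form is $|s\psi+\xi\psi|^2$.

\begin{proposition}\label{stress}
There is a smooth, invariant, positive pair $(N,H)$ on $\R\times\X$ with $\mathcal C(N,H)=0$ and $\mathcal V(N,H)>0$.
\end{proposition}

The rotation of the black hole enters twice, in Lemma~\ref{ring} and in Lemma~\ref{waves}(ii). For an invariant one-form $f$ define the moment
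\[
\mathbf m(f)=\int_\X\bigl(f(\pa_\tau),f(\pa_\varphi)\bigr)\varrho\,dx\,dA\in\R^2 .
\]

\begin{lemma}\label{ring}
Let $D=\{(r-3)^2+z^2<\delta\}\subset\X^\circ$, with $\delta>0$ small.
\begin{enumerate}
\item[(i)] There is a smooth, invariant, trace free symmetric tensor $S$ with $\dv S=0$, which is positive definite in $D$ and vanishes outside $D$.
\item[(ii)] Let $f$ be a smooth invariant one-form, compactly supported in $D$ and preserved by $z\mapsto-z$, with $\mathbf m(f)=0$. Then $f=\dv S'$ for a smooth, invariant, trace free symmetric tensor $S'$ compactly supported in $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinates $(t,\varphi_0;r,z)$ the metric is block diagonal, and
\begin{equation}\label{divS}
(\dv S)_\beta=|\hat g|^{-1/2}\pa_\alpha\bigl(|\hat g|^{1/2}S^\alpha{}_\beta\bigr)+\tfrac12(\pa_\beta\hat g^{\alpha\gamma})S_{\alpha\gamma}.
\end{equation}
By \eqref{BL}, the covector $k=-dt+l\,d\varphi_0$ is null when
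\[
\mathcal H(r,z,l):=-\frac{(r^2+a^2-al)^2}{\Delta}+\frac{(l-a(1-z^2))^2}{1-z^2}=0 .
\]
At $(r,z)=(3,0)$ we have $\Delta=3+a^2$. There are two simple roots $l_\pm=\pm3\sqrt\Delta-2a$, at which
\[
\pa_r\mathcal H=\mp\frac{36a(\sqrt\Delta\mp a)}\Delta,\qquad \pa_z^2\mathcal H=2(l_\pm^2-a^2)>0 .
\]
The roots continue to functions $l_\pm(r,z)$, even in $z$, and define null covector fields $k_\pm$. For any invariant function $\sigma$, formula \eqref{divS} gives $\dv(\sigma k_\pm\otimes k_\pm)=\sigma f_\pm$, where
\[
f_\pm=\frac1{2\varrho}\bigl(\pa_r\mathcal H\,dr+\pa_z\mathcal H\,dz\bigr)\Big|_{l=l_\pm}=\alpha_\pm dr+\beta_\pm z\,dz,\qquad
\alpha_+<0<\alpha_-,\quad\beta_\pm>0 .
\]
Near $(3,0)$ we can therefore write any form $\alpha\,dr+\beta z\,dz$ as $\sigma_+f_++\sigma_-f_-$ by inverting a smooth $2\times2$ matrix. Both $\sigma_\pm$ are nonnegative if $|\alpha|\le c\beta$, for a fixed $c>0$.

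For (i), let $\mathbf n$ be the unit covector proportional to $dt$, and put $S_0=\hat g+4\mathbf n\otimes\mathbf n$. This tensor is trace free and positive definite. By \eqref{divS} and symmetry in $z$, we have $\dv S_0=\alpha_0dr+\beta_0z\,dz$ with $\alpha_0,\beta_0$ smooth. Let $y=(r-3)^2+z^2$, and let $\chi(y)=e^{-1/(\delta-y)}$ for $y<\delta$ and $\chi=0$ otherwise. Then
\[
-\dv(\chi S_0)=\bigl(-2(r-3)\chi'-\alpha_0\chi\bigr)dr+\bigl(-2\chi'-\beta_0\chi\bigr)z\,dz .
\]
Since $-\chi'\ge\delta^{-2}\chi$, the two coefficients satisfy $|\alpha|\le C\sqrt\delta\,\beta$. So the right side equals $\sigma_+f_++\sigma_-f_-$ with $\sigma_\pm\ge0$, and we take
\[
S=\chi S_0+\sigma_+k_+\otimes k_++\sigma_-k_-\otimes k_- .
\]

For (ii), symmetry shows that the $(r,z)$ part of $f$ has the form $\alpha\,dr+\beta z\,dz$. It is produced by the tensors $k_\pm\otimes k_\pm$ as above. For $A\in\{t,\varphi_0\}$, the function $|\hat g|^{1/2}f_A$ has integral zero over the disc $\{y<\delta\}$. It is thus the divergence of a vector field compactly supported in the disc. By \eqref{divS}, this yields mixed components $S'_{rA}$, $S'_{zA}$ that produce $f_A$. They contribute neither to the trace nor to the $(r,z)$ part of the divergence.
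\end{proof}

Fix $\omega=\omega_H/2$. Let $\mathcal W_m$ be the space of modes $Rh$ of frequency $(\omega,m)$ with $h\in C_c^\infty(D)$. These are smooth on $\X$ and solve $L\psi=0$ outside a compact subset of $D$. By \eqref{Pmode}, \eqref{bends} and \eqref{VC}, their Gram data satisfy $\mathbf m(\mathcal C)=J(\psi)\,(-\omega,m)$, where
\begin{equation}\label{flux}
J(\psi)=\Im\int_\X\bar\psi P\psi\,dx\,dA=\omega\|\psi(0)\|_{L^2(\Sp^2)}^2+2x_+(\omega-m\omega_H)\|\psi(x_+)\|^2_{L^2(\Sp^2)} .
\end{equation}

\begin{lemma}\label{waves}
\begin{enumerate}
\item[(i)] Some finite direct sum of elements of $\mathcal W_0$ and $\mathcal W_1$ has positive Gram data.
\item[(ii)] The form $J$ takes both signs on $\mathcal W_1$, and also on $\mathcal W_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the standard duality proof of Runge approximation. Let $\mathcal Z$ be the union of $\pa\X$ and one orbit of $\pa_\varphi$. Let $\Lambda$ be a continuous linear functional on smooth modes of frequency $(\omega,m)$, supported in $\mathcal Z$, which annihilates $\mathcal W_m$. We claim that $\Lambda\psi=0$ whenever $\psi$ is smooth and $P\psi=0$ near $\mathcal Z$.

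By Lemma~\ref{smooth} and the closed graph theorem, $w=\Lambda R$ is a distribution in $\X^\circ$; we extend it by zero to the other azimuthal numbers. For $v\in C_c^\infty(\X\setminus\mathcal Z)$ we have $w(Pv)=\Lambda v=0$. So $w$ solves the transposed equation in the connected set $\X\setminus\mathcal Z$. It vanishes in $D$, hence in all of this set. Therefore $\Lambda\psi=w(P\psi)=0$, as claimed.

We apply the claim to separated solutions of $P\psi=0$ multiplied by cutoffs in $x$. Near an end we use the solutions satisfying the boundary condition there. They are nonzero at that end, and smooth by Lemma~\ref{smooth}. Their boundary values are the eigenfunctions of $\mathcal L$. It follows that the pairs $(\psi(0),\psi(x_+))$, $\psi\in\mathcal W_m$, are dense among pairs of $L^2$ functions with azimuthal number $m$. The two coefficients in \eqref{flux} have opposite signs for $m=1,2$, so (ii) follows.

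For (i), fix $p\in\X$, a real number $s$, and a real vector $\xi=\xi^\tau\pa_\tau+\xi^x\pa_x+\xi'$ with $\xi'$ tangent to $\Sp^2$. Suppose that $\Lambda\psi=(s\psi+\xi\psi)(p)$ vanishes on $\mathcal W_0$ and $\mathcal W_1$. By compactness it suffices to show that $(s,\xi)=0$. The claim and density give
\[
(s-i\omega\xi^\tau)u+\xi'u+\xi^xu_1=0\qquad\text{at }p
\]
for all smooth $u$ on $\Sp^2$ with azimuthal number $0$ or $1$. If $p\in\X^\circ$, the normal derivative $u_1$ is arbitrary. If $p\in\pa\X$, then \eqref{Pmode} gives $u_1=(\Gamma'+2ib)^{-1}(\mathcal L-c)u$. Some axisymmetric $u$ has $u=du=0$ and $\mathcal Lu\ne0$ at $p$, so $\xi^x=0$ in both cases. Taking $u=1$ gives $s=\xi^\tau=0$. Taking $u=z$ and $u=\sin\theta\,e^{i\varphi}$ gives $\xi'=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{stress}]
Start from the Gram data of Lemma~\ref{waves}(i). Every vector in $\R^2$ is a nonnegative combination of $\pm(-\omega,1)$ and $\pm(-\omega,2)$. By Lemma~\ref{waves}(ii) we can thus add Gram data of further modes so that $\mathbf m(\mathcal C)=0$. Then add the reflection of the result under $z\mapsto-z$.

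We obtain a positive pair $(N,H_0)$ whose $\mathcal V$ and $\mathcal C$ are compactly supported in $D$. Lemma~\ref{ring}(ii) gives $\mathcal C(N,H_0)=\dv S'$. For any function $\beta$ and any trace free tensor $S''$ we have
\[
\mathcal V(0,S''-\beta\hat g)=\beta,\qquad\mathcal C(0,S''-\beta\hat g)=\dv S'' .
\]
Take $\beta=-\mathcal V(N,H_0)$, and set
\[
H=H_0+(KS-S'-\beta\hat g)-\eta\hat g .
\]
Then $\mathcal C(N,H)=0$ and $\mathcal V(N,H)=\eta$. For large $K$ the tensor in parentheses is nonnegative. Hence $(N,H)$ is positive for small $\eta>0$.
\end{proof}

\section{The field and a smooth potential}

\subsection{The field}

We use the equivariant Nash theorem of Moore and Schlafly \cite{MS}: a closed Riemannian manifold with an isometric action of a compact Lie group has a smooth equivariant isometric embedding into a finite dimensional orthogonal representation. We need a version with values in a sphere. We write $d\Xi^2$ for the tensor $\pa_\alpha\Xi\cdot\pa_\beta\Xi$.

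\begin{lemma}\label{nash}
Let a torus act by isometries on a closed connected Riemannian manifold with metric $h$. There is a smooth equivariant map $\Xi$ into a finite dimensional orthogonal representation with $|\Xi|=1$ and $d\Xi^2=h$.
\end{lemma}

\begin{proof}
Let $\delta>0$ be small, and let $f$ be an $\R^d$ valued map with $df^2=(2-\delta)h$. The map $d^{-1/2}(e^{i\sqrt d f_j})_{j\le d}$ has unit length and induces the same metric. Expand it in characters of the torus, with components $f^{(k)}$. By Parseval's identity and the invariance of $h$,
\[
\sum|f^{(k)}|^2=1,\qquad \sum(df^{(k)})^2=(2-\delta)h,
\]
with convergence in $C^\infty$. Normalizing a large finite direct sum of the $f^{(k)}$ gives an equivariant $\Xi_1$ with $|\Xi_1|=1$ and $0<2h-d\Xi_1^2\le2\delta h$.

By \cite{MS} there is an equivariant $y$ with $dy^2=2h-d\Xi_1^2$. After subtracting its mean, $s=|y|^2$ is $O(\delta)$. Let
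\[
\Xi_2=\bigl(\sqrt{1-2s}\,y,\ y\otimes y,\ \gamma(s)\bigr),
\]
where $\gamma$ is a plane curve with
\[
|\gamma|^2=1-s+s^2,\qquad|\gamma'|^2=\frac12-\frac s{1-2s}.
\]
Such a curve exists near $s=0$, because $(|\gamma|')^2=\frac14<\frac12$ there. Direct computation gives $|\Xi_2|=1$ and $d\Xi_2^2=dy^2$. Take $\Xi=2^{-1/2}(\Xi_1,\Xi_2)$.
\end{proof}

Let $(N,H)$ be given by Proposition~\ref{stress}. Positivity means that $N>0$ and that
\[
h=N^{-1}H-\tfrac14N^{-2}dN^2
\]
is a Riemannian metric. Choose small $\eta,\nu>0$ with $\nu/\omega_H$ irrational, and put $\mathbf e=e^{-i\nu\tau}$. Define a metric $h_1$ by
\[
h=\eta^2\bigl(4\nu^2d\tau^2+\tfrac23dx^2+g_{\Sp^2}\bigr)+(1-\eta^2)(\nu^2d\tau^2+h_1).
\]
Identify $\tau$ modulo $\pi/\nu$, and extend $h_1$ to an invariant metric on a closed manifold by including $[0,x_+]$ in a circle. Lemma~\ref{nash} gives a real $\Xi$ with $|\Xi|=1$ and $d\Xi^2=h_1$. In a suitable unitary basis, the components of $\mathbf e\,\Xi$ are modes of frequencies $(j\nu,m)$ with $j$ odd. Choose $J\ge3$ larger than all the $|j|$ and $|m|$ that occur.

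Normalize the spherical harmonics so that $\sum_m|Y_{\ell m}|^2=1$. Then $\sum_m dY_{\ell m}^2=\frac12\ell(\ell+1)g_{\Sp^2}$. Choose strictly positive probability vectors $(\alpha_j)_{0<|j|\le J}$ and $(\beta_\ell)_{0\le\ell\le J}$ with $\sum\alpha_jj^2=4$ and $\sum\beta_\ell\ell(\ell+1)=2$. The vector $\mathbf c$ with components
\[
(\alpha_j\beta_\ell/3)^{1/2}\,\mathbf e^je^{ikx}Y_{\ell m},\qquad0<|j|\le J,\quad|k|\le1,\quad|m|\le\ell\le J,
\]
has $|\mathbf c|=1$ and $d\mathbf c^2=4\nu^2d\tau^2+\frac23dx^2+g_{\Sp^2}$. Define
\[
\Theta=\bigl(\eta\,\mathbf c,\ \sqrt{1-\eta^2}\,\mathbf e\,\Xi\bigr),\qquad\psi_0=\sqrt N\,\Theta\in\C^{n_0}.
\]
Then $|\Theta|=1$ and $d\Theta^2=h$, so $\psi_0$ has Gram data $(N,H)$. By \eqref{VC},
\begin{equation}\label{compat}
\psi_0\cdot L\psi_0>0,\qquad L\psi_0\cdot d\psi_0=\tfrac14d(\psi_0\cdot L\psi_0).
\end{equation}

Each component of $\psi_0$ is a mode of admissible frequency $(j\nu,m)$. We call $(j,m)$ its \emph{label}. After conjugating some components we may assume $m\ge0$. The components of $\mathbf c$ span all $2$-jets at every point. Hence $\psi_0$ is \emph{free}: the vectors $\psi_0$, $\pa_\alpha\psi_0$ and $\pa_\alpha\pa_\beta\psi_0$ $(\alpha\le\beta)$ are linearly independent over $\R$ everywhere.

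\subsection{The potential}

Let $\T$ be the torus of translations in $\varphi$ and in $\tau$ modulo $2\pi/\nu$. It acts diagonally on $\C^{n_0}$ according to the labels, and $\psi_0$ is equivariant. Consider the $\T$-invariant monomials in the coordinates of $\C^{n_0}$ and their conjugates. Let $q$ list the real and imaginary parts of those of degree two, and let $B$ list those of degree three.

We denote by $\mathcal F$ the space of functions on $\C^{n_0}\setminus0$, positively homogeneous of degree four, whose restriction to the unit sphere $\Sp$ is a smooth function of $(q,B)$. The bound on the degrees of the invariants is what will let us reach a quartic polynomial.

\begin{lemma}\label{extend}
Let $f:\R\times\X\to\C^{n_0}$ be smooth and equivariant, with $f\cdot d\psi_0=\frac14d(f\cdot\psi_0)$. Then $f=\nabla F(\psi_0)$ for some $F\in\mathcal F$. If $f\cdot\psi_0>0$, then $F$ can be chosen positive.
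\end{lemma}

\begin{proof}
Let $y=\sin\theta\,e^{i\varphi}$. A smooth mode with label $(j,m)$, $m\ge0$, has the form $\mathbf e^jy^mu(x,z)$ with $u$ smooth. We always extend such functions $u$ to $\R^2$.

The components of $\mathbf c$ provide two kinds of functions on $\Sp$. For $0<|j|\le J$ and $0\le m\le J$ there is a multiple $c_{j,m}$ of a coordinate with $c_{j,m}(\Theta)=\mathbf e^jy^m$. Also, since $\mathbf c$ contains multiples of $\mathbf e$, $\mathbf ez$ and $\mathbf ee^{ix}$, there are smooth real functions $\mathsf x,\mathsf z$ of $q$ with $\mathsf x(\Theta)=x$ and $\mathsf z(\Theta)=z$.

The following functions $\mathcal R_i$ on $\Sp$ vanish on the image of $\Theta$:
\begin{gather*}
|c_{1,0}|^2-1,\qquad|c_{1,1}|^2+\mathsf z^2-1,\qquad c_{-1,0}-\overline{c_{1,0}},\\
c_{j+j',m+m'}-c_{j,m}c_{j',m'},\qquad\psi_\alpha-u_\alpha(\mathsf x,\mathsf z)c_{j,m}.
\end{gather*}
The fourth family runs over all labels for which it is defined. In the fifth, $\psi_\alpha$ runs over the remaining coordinates, and $\Theta_\alpha=\mathbf e^jy^mu_\alpha$.

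The last three kinds of relation express every coordinate in terms of $(c_{1,0},c_{1,1},\mathsf x,\mathsf z)\in\C^2\times\R^2$. The first two are independent conditions on these six real quantities. Hence the common kernel of the $d\mathcal R_i$ along the image has dimension at most four, and so it is the tangent space of the image. Likewise, a common zero of the $\mathcal R_i$ with $\mathsf x\in[0,x_+]$ lies in the image.

The invariant function $\frac14N^{-2}f\cdot\psi_0$ is a smooth function of $(x,z)$. Substituting $(\mathsf x,\mathsf z)$ extends it to a function $\Phi_0$ on $\Sp$. The vector
\[
\mathbf v=N^{-3/2}f-N^{-2}(f\cdot\psi_0)\Theta
\]
is tangent to $\Sp$, and the hypothesis gives $\mathbf v\cdot d\Theta=d(\Phi_0(\Theta))$. So $\mathbf v-\nabla_\Sp\Phi_0$ is normal to the image. It therefore equals $\sum\Re(\bar f_i\nabla_\Sp\mathcal R_i)$ for some smooth functions $f_i$, where the real part refers to the complex values of $\mathcal R_i$.

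After averaging over $\T$, each $f_i$ is a mode with the same label as $\mathcal R_i$. It extends to $\Sp$ as $\tilde f_i=c_{j,m}u_i(\mathsf x,\mathsf z)$, with the convention $c_{0,0}=1$. Set
\[
\Phi=\Phi_0+\sum\Re\bigl(\overline{\tilde f_i}\,\mathcal R_i\bigr)+K\Bigl(\sum|\mathcal R_i|^2+\beta(\mathsf x)\Bigr),
\]
where $\beta\ge0$ is smooth and vanishes exactly on $[0,x_+]$. Expanding each term shows that $\Phi$ is a smooth function of $(q,B)$. Its homogeneous extension satisfies
\[
\nabla F(\psi_0)=N^{3/2}(4\Phi_0\Theta+\mathbf v)=f.
\]
If $f\cdot\psi_0>0$, then $\Phi$ is positive on the image, and hence on all of $\Sp$ when $K$ is large.
\end{proof}

By \eqref{compat}, there is a positive $F\in\mathcal F$ with $L\psi_0=\nabla F(\psi_0)$.

\section{Nondegeneracy}

The two symmetries force us to treat two frequencies as unknowns. For $\sigma=(\sigma_1,\sigma_2)$ near $0$, assign to a component with label $(j,m)$ the admissible frequency
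\[
\bigl(j(\nu+\sigma_1)+m\sigma_2,\ m\bigr).
\]
Let $P_\sigma$ and $R_\sigma$ be the resulting diagonal operators. Let $Y$ be the real Banach space of $\C^{n_0}$ valued functions in $Y^2$ whose components have the prescribed azimuthal numbers. For every $\sigma$, time evolution acts through $\T$. So for $\T$-invariant $F$, equation \eqref{conf} reduces to $P_\sigma\psi=\varrho\nabla F(\psi)$ on $\X$.

The linearization at $(\psi_0,0)$ is the operator $\mathcal A:Y\times\R^2\to Y$ given by
\[
\mathcal A(v,\sigma)=v-\mathcal K(v,\sigma),\qquad
\mathcal K(v,\sigma)=R_0\bigl(\varrho\nabla^2F(\psi_0)v-(\sigma\cdot\pa_\sigma P_\sigma|_{0})\psi_0\bigr).
\]
By Lemma~\ref{res}, $\mathcal K$ is compact. Hence $\mathcal A$ is Fredholm of index two.

\begin{proposition}\label{nondeg}
There is a positive $F\in\mathcal F$ with $L\psi_0=\nabla F(\psi_0)$ for which $\mathcal A$ is surjective.
\end{proposition}

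We call a vector \emph{tangential} at a point if it lies in the real span of $\psi_0$ and its first derivatives there.

\begin{lemma}\label{rigid}
Suppose that $Lv=\nabla^2F(\psi_0)v$ on a connected open subset of $\R\times\X^\circ$, and that $v$ is smooth and tangential there. Then $v=\xi\psi_0$, where $\xi$ is a constant linear combination of $\pa_\tau$ and $\pa_\varphi$.
\end{lemma}

\begin{proof}
Write $v=(\xi+s)\psi_0$, with $\xi$ a vector field and $s$ a function. By the chain rule and homogeneity, $\nabla^2F(\psi_0)v=(\xi+3s)L\psi_0$. So the scalar operator $L(\xi+s)-(\xi+3s)L$ annihilates $\psi_0$. It has order at most two and $\psi_0$ is free, so it vanishes. Its principal symbol gives $\mathcal L_\xi\hat g=2s\hat g$. It remains to recall why Kerr has no local conformal Killing fields other than the stated ones; for these $s=0$.

The flow of $\xi$ takes $g$ to Ricci flat metrics $e^{2u}g$. The Bianchi identities give $W_{\alpha\beta\gamma\delta}\nabla^\delta u=0$, and since the Weyl tensor has type D, $u$ is constant. The flow thus multiplies the Weyl scalar $-(r-iaz)^{-3}$ by a real constant, so it multiplies $r$ and $z$ by a common constant. It must then multiply $g^{-1}(dz,dz)=(1-z^2)/\rho^2$ by a constant as well. This forces $r$ and $z$ to be preserved, and $u=0$.

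Hence $\xi=\xi^A\pa_A$, $A\in\{t,\varphi_0\}$, is a Killing field. Killing's equation says that $\xi^A$ is independent of $(r,z)$, and that the matrix $\pa_B\xi^A$ is skew with respect to $g_{AB}(r,z)$ for all $(r,z)$. The conformal class of $g_{AB}$ is not locally constant, so this matrix vanishes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nondeg}]
Among the positive $F\in\mathcal F$ with $L\psi_0=\nabla F(\psi_0)$, choose one for which the cokernel of $\mathcal A$ has least dimension. Suppose this dimension is not zero. Then there is $\Lambda\in Y^*\setminus0$ with $\Lambda\mathcal A=0$. Also $\dim\ker\mathcal A\ge3$, so the kernel contains some $(v,\sigma)$ outside the span of $(\pa_\tau\psi_0,0)$ and $(\pa_\varphi\psi_0,0)$.

\emph{Step 1: $v$ is not tangential on any open set.} The function $v$ is smooth in the interior. With $\xi_1=\nu^{-1}\sigma_1\pa_\tau-\sigma_2\pa_\varphi$, the function $v+\tau\xi_1\psi_0$ solves the equation of Lemma~\ref{rigid}. Suppose $v$ is tangential on an open set, which we may take to be connected and invariant. The lemma gives $v+\tau\xi_1\psi_0=\xi\psi_0$ there. Boundedness in $\tau$ forces $\sigma=0$. Unique continuation then gives $v=\xi\psi_0$ everywhere, contrary to the choice of $(v,\sigma)$.

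\emph{Step 2: the adjoint solution.} Define an equivariant distribution $w$ by
\begin{equation}\label{wdef}
\int_\X w\cdot h\,dx\,dA=\Lambda R_0h,\qquad h\in Y\cap C_c^\infty(\X^\circ).
\end{equation}
These $h$ are dense in $Y$ for the norm $\|\cdot\|_{2,*}$. Since $\Lambda=\Lambda R_0\varrho\nabla^2F(\psi_0)$, the bound \eqref{Rbound} shows that $w\ne0$. For every $u\in Y$ that is smooth on $\X$ we have
\begin{equation}\label{adj}
\Lambda R_0\bigl(Pu-\varrho\nabla^2F(\psi_0)u\bigr)=\Lambda\mathcal A(u,0)=0 .
\end{equation}
Taking $u$ compactly supported in $\X^\circ$ gives $Lw=\nabla^2F(\psi_0)w$. So $w$ is smooth in the interior.

We claim that $w$ is not tangential on any open set either. Otherwise Lemma~\ref{rigid} and unique continuation give $w=\xi\psi_0$ everywhere, with $\xi\ne0$. Then $w$ is smooth on $\X$, and \eqref{wdef} holds for all $h\in Y$ by density. Take $u=\chi(x)\pa_\tau w$ in \eqref{adj}, with $\chi=1$ near $0$ and $\chi=0$ near $x_+$. Green's formula and \eqref{G} give
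\[
0=\int_\X(w\cdot Pu-u\cdot Pw)\,dx\,dA=2\int_{x=0}|\pa_\tau w|^2dA\ge2\nu^2\int_{x=0}|\xi\psi_0|^2dA .
\]
This contradicts the positivity of $H$.

\emph{Step 3: changing the Hessian.} By Steps 1 and 2 there is an interior point $p$, off the axis, where neither $v$ nor $w$ is tangential. The torus acts freely near $p$. So there is a smooth equivariant $f$, everywhere orthogonal to $\psi_0$ and its first derivatives, with $(f\cdot v)(f\cdot w)\ne0$ at $p$.

Lemma~\ref{extend} gives $F_1\in\mathcal F$ with $\nabla F_1(\psi_0)=f$, and Euler's identity gives $F_1(\psi_0)=0$. Let $F_2\in\mathcal F$ equal $\beta(\mathsf x,\mathsf z)F_1^2$ on $\Sp$, where $\beta\ge0$ is a bump function concentrated near $(x(p),z(p))$. Then $\nabla F_2(\psi_0)=0$, while
\[
\Lambda R_0\bigl(\varrho\nabla^2F_2(\psi_0)v\bigr)=2\int_\X\beta N^{-2}(f\cdot v)(f\cdot w)\,\varrho\,dx\,dA\ne0 .
\]

For small $t$, the potential $F+tF_2$ is positive and has the same gradient along $\psi_0$. Its linearized operator is $\mathcal A+t\mathcal A'$, and we have just shown that the induced map $\mathbf M:\ker\mathcal A\to\operatorname{coker}\mathcal A$ of $\mathcal A'$ is nonzero. By Lyapunov--Schmidt reduction, the cokernel of $\mathcal A+t\mathcal A'$ is isomorphic to that of a matrix $t\mathbf M+O(t^2)$. For small $t\ne0$ its dimension is smaller than that of $\operatorname{coker}\mathcal A$. This contradicts the choice of $F$.
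\end{proof}

\section{A polynomial potential}

Fix $F$ as in Proposition~\ref{nondeg}. We first approximate it by a critical value of a quartic form in more variables. The construction combines two classical devices: the reduction of polynomial relations to quadratic ones by extra variables, and the enforcement of constraints by a large penalty.

\begin{lemma}\label{quartic}
For each $\eta>0$ there are a positive definite quartic form $\Q(\psi,\zeta)$ on some $\C^{n_0}\times\R^{n_1}$ and a smooth map $Z:\C^{n_0}\setminus0\to\R^{n_1}$, positively homogeneous of degree one, such that
\[
\pa_\zeta\Q(\psi,Z(\psi))=0,\qquad\pa_\zeta^2\Q(\psi,Z(\psi))>0,\qquad\|\Q(\cdot,Z(\cdot))-F\|_{C^4(\Sp)}<\eta .
\]
Both $\Q$ and $Z$ are invariant under the action of $\T$ on $\psi$.
\end{lemma}

\begin{proof}
By the Weierstrass theorem we may assume that
\[
F=|\psi|^4\Phi\bigl(q/|\psi|^2,B/|\psi|^3\bigr),
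\]
where $\Phi$ is a real polynomial of some degree $d$. The variables $\zeta$ consist of scalars $\zeta_0$ and $\zeta_*$, a vector $\zeta_1=(\zeta',\zeta'')$ in the real vector space where $(q,B)$ takes values, and tensors $\zeta_j$ of order $j$ over that space, $2\le j\le d$. For a large constant $C$ let
\[
W_1=(\zeta_0^2-|\psi|^2)^2+|\zeta_0\zeta'-q(\psi)|^2+\sum_{j=1}^{d-1}|\zeta_0\zeta_{j+1}-\zeta_j\otimes\zeta_1|^2
+\Bigl(\zeta_*^2+\sum_{j=1}^d|\zeta_j|^2-C|\psi|^2\Bigr)^2 .
\]
At a zero of $W_1$ other than the origin we have $\zeta_0=\pm|\psi|\ne0$.

Each cubic monomial $B_l$ satisfies $|B_l|^2=|\psi_\alpha|^2|\psi_\beta|^2|\psi_\gamma|^2$ for some indices depending on $l$. Let $\zeta'_\alpha$ be the entry of $\zeta'$ that corresponds to the invariant $|\psi_\alpha|^2$. Define the quartic form
\[
W_2=\sum_l\Bigl(\zeta_0^2|\zeta_l''|^2-2\Re\bigl(\overline{\zeta_l''}B_l(\psi)\bigr)+\zeta'_\alpha\zeta'_\beta|\psi_\gamma|^2\Bigr).
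\]
On $\{W_1=0\}\setminus0$ it equals $\sum_l|\zeta_0\zeta''_l-B_l/\zeta_0|^2$. At the common zeros of $W_1$ and $W_2$ with $\zeta_0>0$ we therefore have
\[
\zeta_j=|\psi|\,\bigl(q/|\psi|^2,B/|\psi|^3\bigr)^{\otimes j},\qquad0\le j\le d .
\]
So there is a quartic form $W_3$, namely $\zeta_0^3$ times a linear form in $\zeta_0,\dots,\zeta_d$, which equals $F(\psi)>0$ at these points. The common zeros with $\zeta_0<0$ are their negatives, so $W_3$ is positive there too.

By compactness, $K_2W_2+W_3$ is positive on $\{W_1=0\}\setminus0$ when $K_2$ is large. Consequently
\[
\Q=K_1W_1+K_2W_2+W_3
\]
is positive definite when $K_1$ is large depending on $K_2$.

To find $Z$, let $\psi\in\Sp$ and work near the common zero with $\zeta_0,\zeta_*>0$, which exists because $C$ is large. Let $\mathsf n$ be the vector of expressions that are squared in $W_1$. The constraints are triangular, so $(\mathsf n,\zeta'')$ are local coordinates for $\zeta$.

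On $\mathsf n=0$, the function $W_2$ has a nondegenerate minimum in $\zeta''$. By the implicit function theorem in $1/K_2$, so does $K_2W_2+W_3$, at distance $O(1/K_2)$ and with value $F+O(1/K_2)$. Fix $K_2$ large. The critical point equations for $\Q$ are
\[
2\mathsf n+K_1^{-1}\pa_{\mathsf n}(K_2W_2+W_3)=0,\qquad\pa_{\zeta''}(K_2W_2+W_3)=0 .
\]
The implicit function theorem in $1/K_1$ gives a nondegenerate local minimum $Z(\psi)$, and the value changes by $O(1/K_1)$. All these errors hold in $C^4(\Sp)$. Local uniqueness makes $Z$ invariant, and we extend it by homogeneity.
\end{proof}

The quartic form that we finally use is
\begin{equation}\label{Fstar}
F_*(\psi,\tilde\zeta)=\Q(\psi,\tilde\zeta/\eps),
\end{equation}
with $\eps$ small. For $\Psi=(\psi,\eps\zeta)$ with $\zeta$ invariant, the equation $L\Psi=\nabla F_*(\Psi)$ reads
\begin{equation}\label{system}
P_\sigma\psi=\varrho\,\pa_\psi\Q(\psi,\zeta),\qquad\eps^2P\zeta=\varrho\,\pa_\zeta\Q(\psi,\zeta).
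\end{equation}
Let $a_*$ denote the value of $a$ used so far.

\begin{proposition}\label{poly}
There are $\Q$ and $\eps$ such that, for every $a$ in a neighborhood of $a_*$, the system \eqref{system} has a solution $(\psi,\zeta,\sigma)$ with $\sigma$ small and $|\psi|\approx1$ on $\X$. The functions $\psi$ and $\zeta$ are smooth for $0<x\le x_+$, and they are bounded on $\X$ together with their first derivatives.
\end{proposition}

\begin{proof}
\emph{Step 1: a fixed point problem.} Let $\mathcal B$ be a bounded right inverse of $\mathcal A$. For $u\in Y$ write $\mathcal Bu=(v,\sigma)$ and $\psi=\psi_0+v$. Given a nonlinearity $\mathcal G$, set
\[
\mathcal T_{\mathcal G,a}(u)=R_{\sigma,a}\bigl(\varrho_a\mathcal G(\psi)\bigr)-\psi_0-\mathcal K\mathcal Bu .
\]
Since $u=v-\mathcal K\mathcal Bu$, a fixed point gives $\psi=R_{\sigma,a}(\varrho_a\mathcal G(\psi))$.

For $a=a_*$ we have
\[
R_\sigma\bigl(\varrho\nabla F(\psi)\bigr)-\psi_0=R_\sigma\bigl(\varrho\nabla F(\psi_0+v)-P_\sigma\psi_0\bigr)
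=\mathcal K(v,\sigma)+o(\|v\|_Y+|\sigma|),
\]
because $\psi_0$ is smooth and $R_\sigma$ is norm continuous. So we can fix a small $\delta>0$ such that, whenever $\|u\|_Y\le\delta$, we have $|\psi|\approx1$ and
\[
\|\mathcal T_{\nabla F,a_*}(u)\|_Y\le\delta/2.
\]
Let $C_0$ bound $2\|\varrho_a\nabla F(\psi)\|_Y$ for these $u$ and for $a$ in a small compact neighborhood of $a_*$. Let $\mathcal S$ be the intersection of the ball $\|u\|_Y\le\delta$ with the closed convex hull of
\[
\{R_{\sigma,a}h-\psi_0-\mathcal K\mathcal Bu:\ \|h\|_Y\le C_0,\ \|u\|_Y\le\delta,\ a\text{ in this neighborhood}\}.
\]
It contains $0$, and it is compact by Lemma~\ref{res}. Suppose that $a$ is close enough to $a_*$, and that $\mathcal G(\psi)$ is continuous in $u\in\mathcal S$ and uniformly close enough to $\nabla F(\psi)$ in $Y$. Then $\mathcal T_{\mathcal G,a}$ maps $\mathcal S$ into itself, and Schauder's theorem gives a fixed point.

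\emph{Step 2: eliminating $\zeta$.} Choose $\Q$ by Lemma~\ref{quartic} with $\eta$ small. Then $\pa_\psi\Q(\psi,Z(\psi))$, which is the gradient of $\Q(\cdot,Z(\cdot))$, is close to $\nabla F(\psi)$ in $Y$.

For $u\in\mathcal S$ put $\mathbf b=\varrho\,\pa_\zeta^2\Q(\psi,Z(\psi))$ and $T_\eps=(\mathbf b-\eps^2P)^{-1}$. By Lemma~\ref{zero}, $T_\eps$ is bounded on $Y^2$ uniformly in $u$, $a$ and $\eps$. With $\zeta=Z(\psi)+y$, the second equation in \eqref{system} becomes
\begin{equation}\label{slave}
y=(T_\eps\mathbf b-1)Z(\psi)-T_\eps\mathcal N(y),
\end{equation}
where $\mathcal N$ contains the terms of $\varrho\,\pa_\zeta\Q$ that are quadratic and cubic in $y$.

For smooth invariant $h$ we have $(T_\eps\mathbf b-1)h=\eps^2T_\eps Ph=O(\eps^2)$. Such $h$ are dense, and the functions $Z(\psi)$, $u\in\mathcal S$, form a compact subset of $Y^2$. So the first term on the right of \eqref{slave} tends to zero as $\eps\to0$, uniformly in $u$ and $a$. The contraction principle gives a solution $y$, continuous in $u$, which also tends to zero uniformly. Fix $\eps$ small and apply Step 1 to
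\[
\mathcal G(\psi)=\pa_\psi\Q(\psi,Z(\psi)+y).
\]
This solves \eqref{system} for all $a$ near $a_*$. We may also assume that $\varrho\,\pa_\zeta^2\Q(\psi,\zeta)\ge c>2\eps^2$.

\emph{Step 3: regularity.} We have
\[
\psi=R_\sigma(\varrho\,\pa_\psi\Q),\qquad \zeta=(1-\eps^2P)^{-1}(\zeta-\varrho\,\pa_\zeta\Q).
\]
Both operators gain angular derivatives, so $\psi,\zeta\in Y^\infty$. The equations and \eqref{horreg} then give smoothness for $0<x\le x_+$.

Near $x=0$, \eqref{scri1} shows that $x\pa_x\psi$ and $x\pa_x\zeta$ are bounded in every $H^s$. The equation then bounds $(x\pa_x)^2\zeta$, and \eqref{scri2} bounds $\pa_x\psi$.

It remains to show that $\dot\zeta=x\pa_x\zeta$ is $O(x)$. Apply $x\pa_x$ to the equation for $\zeta$. The preceding bounds give $[x\pa_x,P]\zeta=O(x)$, and hence
\[
\eps^2P\dot\zeta=\varrho\,\pa_\zeta^2\Q\,\dot\zeta+O(x).
\]
So $\eps^2P|\dot\zeta|\ge c|\dot\zeta|-Cx$ wherever $\dot\zeta\ne0$. Now $Px\le2x$ and $P(1/x)=0$. For $C'$ large and any $\delta'>0$, the maximum principle on $0<x\le x_+/2$ therefore gives $|\dot\zeta|\le C'x+\delta'/x$. Let $\delta'\to0$.
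\end{proof}

\section{Finite energy data}

We now complete the proof of Theorem~\ref{main}. Let $\Psi=(\psi,\eps\zeta)$ be given by Proposition~\ref{poly}, viewed as a function on $\R\times\X$. Then $x\Psi$ solves \eqref{nlw} with the potential $F_*$ of \eqref{Fstar}, and it is smooth up to the future horizon. Time translations and rotations act on $\Psi$ by orthogonal maps that preserve $F_*$. So $|\Psi|$ and the energy--momentum tensor are invariant. All components of $\psi$ have nonzero time frequency, and hence
\begin{equation}\label{size}
|\Psi|\approx|\pa_\tau\Psi|\approx1 .
\end{equation}
This solution has been radiating since $\tau=-\infty$, and we must remove the early radiation.

Let $\chi(\tau)$ be a cutoff equal to $0$ for $\tau\le-1$ and to $1$ for $\tau\ge0$. Put $\phi_1=\chi(\tau)x\Psi$. The error
\[
e=\Box_g\phi_1-\nabla F_*(\phi_1)=x^3\bigl([L,\chi]\Psi+(\chi-\chi^3)\nabla F_*(\Psi)\bigr)
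\]
is supported in $\{-1\le\tau\le0\}$. It is $O(r^{-3})$, because $\Psi$ has bounded first derivatives. We have $\tau=\at-\tilde r+O(1)$, so for large $\at$ the set $\{|\tau|\le1\}$ meets the slice in a shell of bounded width at $r\approx\at$. Thus, for every $j$,
\begin{equation}\label{errors}
\|\pa_\at^je(\at)\|_{L^2}\lesssim_j\at^{-2},\qquad\|\pa_\at^j\phi_1(\at)\|_{L^6(\tau\le1)}\lesssim_j\at^{-2/3}.
\end{equation}

We look for $\phi=\phi_1+w$ on $\{\at\ge T\}$, with $T$ large and $w$ supported in $\{\tau\le0\}$. The equation is
\[
\Box_gw=\nabla F_*(\phi_1+w)-\nabla F_*(\phi_1)-e,
\]
and we solve it backward from $\at=\infty$. The support condition is preserved because $\tau$ is a time function. On this support $r\gtrsim\at$, so $\pa_t$ is a uniformly timelike Killing field and
\[
\|\pa w(\at)\|_{L^2}\lesssim\int_\at^\infty\|\Box_gw\|_{L^2}.
\]
By the H\"older and Sobolev inequalities and \eqref{errors},
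\[
\|\nabla F_*(\phi_1+w)-\nabla F_*(\phi_1+w')\|_{L^2}\lesssim\bigl(\at^{-4/3}+\|\pa w\|_{L^2}^2+\|\pa w'\|_{L^2}^2\bigr)\|\pa(w-w')\|_{L^2}.
\]
For large $T$ we therefore have a contraction on a ball in the norm $\sup_{\at\ge T}\at\,\|\pa w(\at)\|_{L^2}$.

Taking difference quotients in $\at$ and using \eqref{errors}, we obtain $\|\pa\pa_\at^jw\|_{L^2}\lesssim_j\at^{-1}$ by induction on $j$. The spatial part of $\Box_g$ is elliptic where $\pa_t$ is timelike, so $w$ is smooth.

The solution $\phi$ equals $x\Psi$ in $\{\tau\ge0\}$, where $|\phi|\approx|\pa_\at\phi|\approx|\pa\phi|\approx1/r$ by \eqref{size}. On the slice at time $\at$ this region extends to $r\approx\at$, so it carries energy comparable to $\at$. The energy in $\{\tau\le0\}$ is bounded. After translating time by $T$, we have all the conclusions of Theorem~\ref{main} for the form $F_*$ and every $a$ near $a_*$.

Finally, $a_*\in(0,1)$ was arbitrary. Cover $I$ by finitely many such neighborhoods, with forms $F_*^1,\dots,F_*^k$, and set
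\[
F(\phi^1,\dots,\phi^k)=F_*^1(\phi^1)+\dots+F_*^k(\phi^k).
\]
This is a positive definite quartic form. A solution for any $F_*^i$, extended by zero in the other components, is a solution for $F$. This proves Theorem~\ref{main}. \qed

\end{document}
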